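\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\setlist[enumerate]{label=(\roman*)}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\net}{\mathsf N}
\newcommand{\Ot}{\widetilde O}
\newcommand{\eps}{\varepsilon}

\title{The limit law of the longest cycle in random planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P(n)$ be a uniformly random planar graph on $n$ labelled vertices. We prove that its longest cycle has length asymptotic to a positive constant times $n$, and we determine the limit law of this length. The fluctuations are of order $n^{2/3}$ and follow the Airy distribution of map type. They come entirely from the order of the largest block. The main step is to determine the weight of a heaviest cycle in a random $3$-connected planar map with $m$ randomly weighted edges, up to an error of $m^{5/8+o(1)}$.
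\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Motivation}
The \emph{circumference} $c(G)$ of a graph $G$ is the length of a longest cycle. Ajtai, Koml\'os, and Szemer\'edi \cite{AKS} proved that an Erd\H{o}s--R\'enyi graph of average degree $d>1$ has linear circumference with high probability (\emph{whp}). For large $d$, Anastos and Frieze \cite{AF} obtained a law of large numbers, and Anastos, Erde, Kang, and Pfenninger \cite{AEKP} a central limit theorem.

Much less is known when the graph is required to be planar. Kang and Missethan \cite{KM} studied random planar graphs with $n/2+o(n)$ edges. They conjectured that in the weakly supercritical regime the longest cycle is of the same order as the largest block. The same question is open for the most studied model, the uniformly random planar graph $P(n)$ on the vertex set $\{1,\dots,n\}$.

The blocks of $P(n)$ are well understood. Let $P^c(n)$ be the uniformly random connected planar graph, let $B_1(G)$ be the largest block of $G$, and let $b_1(G)$ be its number of vertices. The \emph{Airy distribution of map type} \cite{BFSS} is the $3/2$-stable law with the continuous positive density
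\[
g(y)=2e^{-2y^3/3}\bigl(y\operatorname{Ai}(y^2)-\operatorname{Ai}'(y^2)\bigr).
\]

\begin{thm}[{\cite[Sections 5 and 6]{GNR}; see also \cite{PS}}]\label{thm:known}
There are constants $\alpha\approx0.9598$, $\zeta\approx1.7921$, and $\xi>0$ for which $P=P^c(n)$ has the following properties.
\begin{enumerate}
\item $\PP[b_1(P)=\lfloor\alpha n+yn^{2/3}\rfloor]\sim n^{-2/3}\xi g(\xi y)$, uniformly for bounded $y$.
\item All other blocks have $O_p(n^{2/3})$ vertices.
\item The largest $3$-connected component has $\zeta n+O_p(n^{2/3})$ edges.
\end{enumerate}
\end{thm}

A large $3$-connected planar graph need not contain a cycle of linear length. Moon and Moser \cite{MM} constructed examples with circumference $O(n^{\log_32})$, and this order is the worst possible.

\begin{thm}[Chen and Yu \cite{CY}]\label{thm:chenyu}
Every $3$-connected planar graph on $n$ vertices has circumference $\Omega(n^{\log_32})$.
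\end{thm}

These theorems place $c(P(n))$ between $\Omega(n^{0.63})$ and $(\alpha+o(1))n$. We know of no better bounds in the literature.

\subsection{Main results}
Our first result gives both the first-order term of the circumference and its limit law.

\begin{thm}\label{thm:main}
There is a constant $0<\kappa<1$ such that the following hold for $P=P(n)$ and for $P=P^c(n)$.
\begin{enumerate}
\item $c(P)=\kappa\, b_1(P)+o_p(n^{2/3})$.
\item The random variable
\[
\frac{\xi}{\kappa}\cdot\frac{c(P)-\kappa\alpha n}{n^{2/3}}
\]
converges in distribution to the Airy distribution of map type.
\item Whp every edge of $B_1(P)$ lies on a cycle of length $(1-o(1))\,c(P)$.
\end{enumerate}
\end{thm}

Thus the circumference is not asymptotically normal, in contrast to the Erd\H{o}s--R\'enyi case.

Theorem~\ref{thm:main} rests on a result for $3$-connected maps. Fix $x>0$. Let $K_m$ be a random rooted $3$-connected planar map with $m$ edges, where a map with $v$ vertices has probability proportional to $x^v$. For edge weights $w=(w_e)$, let $c_w(G)$ be the largest weight of a cycle in $G$.

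\begin{thm}\label{thm:core}
Let $W\ge0$ be a random variable with $\E W^\beta<\infty$ for all $\beta<3/2$. Give the edges of $K_m$ independent weights $w_e$ distributed like $W$. There is a constant $\delta$, depending only on $x$ and the law of $W$, such that for every $\eps>0$ the following hold whp.
\begin{enumerate}
\item $\bigl|c_w(K_m)-\sum_ew_e+\delta m\bigr|\le m^{5/8+\eps}$.
\item Every edge lies on a cycle of weight at least $c_w(K_m)-m^{29/32+\eps}$.
\end{enumerate}
\end{thm}

\begin{coro}\label{cor:core}
There is a constant $\kappa_x>0$ such that, for every $\eps>0$, whp $|c(K_m)-\kappa_xm|\le m^{5/8+\eps}$.
\end{coro}

We use the exponent $5/8$ twice. Since $5/8<2/3$, the error is invisible on the scale of the Airy law. Since $5/8<\log_32$, Theorem~\ref{thm:chenyu} forces $\kappa_x$ to be positive.

\subsection{Related work}
Stufler \cite{Stu} proved local convergence of $P^c(n)$. This does not by itself control the circumference, which depends on connections at all scales. Tutte paths give cycles of linear length in essentially $4$-connected planar graphs (see \cite{WY}), but they do not locate the optimum. Not every natural random planar graph has a cycle of linear length: in random Apollonian networks, whp all paths have length $o(n)$ \cite{EFG}.

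\subsection{Key techniques}
We replace the longest cycle by a best packing of disjoint cycles, where each cycle costs a fixed fee. Two deterministic results show that this relaxation is stable under deleting vertices and is usually almost exact.

The first result rounds a circulation obtained from a potential on the faces, a standard device for planar flows (see \cite{KN}). The second reroutes cycles in logarithmically many concentric rings. It uses the cheapest-solution method of Adler et al.\ \cite{AKKLST}. Gahlawat, Rathod, and Zehavi \cite{GRZ} showed earlier that logarithmically many rings suffice to reroute a cycle through prescribed vertices. We prove the version that we need.

On the probabilistic side we use the bijection of Fusy, Poulalhon, and Schaeffer \cite{FPS} with binary trees. We bound distances by labels on the tree, in the spirit of \cite{CS,ABA}, and we split the tree at three random leaves, as in Aldous \cite{Ald}.

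\subsection{Outline of the paper}
Section~\ref{sec:prelim} fixes the notation and Section~\ref{sec:strategy} describes the argument. Sections~\ref{sec:packings}, \ref{sec:maps}, and \ref{sec:block} state the results that we need on cycle packings, on $3$-connected maps, and on the largest block. The main results are proved in Section~\ref{sec:mainproofs} and the auxiliary ones in Section~\ref{sec:auxproofs}. Section~\ref{sec:discussion} lists open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Graphs are simple, and plane graphs are drawn on the sphere. We write $v(G)$ for the number of vertices of $G$. A \emph{cycle packing} $\cC$ is a possibly empty set of vertex-disjoint cycles. Its number of cycles is $|\cC|$, and $e\in\cC$ means that the edge $e$ lies on one of them. Edge weights are non-negative, and $c_w(G,e)$ is the largest weight of a cycle through $e$.

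We write $X_n=O_p(a_n)$ if $X_n/a_n$ is tight, and $X_n=o_p(a_n)$ if it tends to $0$ in probability. When a large integer $N$ has been fixed, $\Ot(\cdot)$ hides a power of $\log N$. An event holds \emph{with overwhelming probability} (\emph{wop}) if it fails with probability $N^{-\omega(1)}$. Implicit constants may depend on $x$, on the law of $W$, and on fixed parameters such as $\eps$ and $\beta$.

\subsection{Radial distance, holes, and pieces}
Let $G$ be a $2$-connected plane graph. The \emph{points} of its \emph{radial graph} $Q(G)$ are the vertices and faces of $G$, and each vertex is joined to its incident faces. \emph{All distances in $G$ are measured in $Q(G)$.}

Suppose that a set $U$ of vertices, together with the faces incident with $U$, induces a connected subgraph of $Q(G)$. Then the union $G\langle U\rangle$ of the boundaries of these faces is $2$-connected. Indeed, the boundaries are cycles, and any two are linked by a chain of them in which consecutive cycles share an edge.

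\begin{definition}
Let $u$ be a vertex, let $j\ge1$, and let $G_j=G\langle U\rangle$, where $U$ is the set of vertices within distance $2j-2$ of $u$. A \emph{hole of level $j$} at $u$ is a face of $G_j$ that contains a face of $G$ at distance more than $2j$ from $u$. A \emph{piece of level $j$} at $u$ is either a single edge of $G_j$ or the set of all edges inside one hole of level $j$.
\end{definition}

The pieces of level $j$ partition the edges of $G$, and this partition becomes finer as $j$ increases.

\begin{lem}\label{lem:holes}
The holes at $u$ have the following properties.
\begin{enumerate}
\item A hole of level $j$ is an open disc bounded by a cycle whose vertices are at distance $2j$ from $u$. The points inside holes of level $j$ are exactly those at distance more than $2j$.
\item The closure of a hole $D$ of level $j+1$ lies in a hole $D'$ of level $j$, its \emph{parent}.
\item A path that joins two vertices of $\partial D$ and otherwise lies outside $\overline D$ meets $\partial D'$.
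\end{enumerate}
\end{lem}

\subsection{Networks}
A \emph{network} $\net$ is a graph with two ordered unlabelled \emph{poles} and $|\net|$ labelled internal vertices. Let $\net^+$ be obtained from $\net$ by joining the poles if they are not adjacent. We require that $\net$ is a single edge or that $\net^+$ is $2$-connected and planar. A $2$-connected planar graph with a marked $3$-connected component $K$ is the same thing as the graph $K$ with every edge replaced by a network (see \cite{BGW,GNR}).

\begin{thm}[Bender, Gao, and Wormald \cite{BGW}]\label{thm:BGW}
For some $x_0>0$, the number of labelled $2$-connected planar graphs on $k$ vertices is $\Theta(k^{-7/2}x_0^{-k}k!)$.
\end{thm}

A $2$-connected planar graph on $k$ vertices has between $k$ and $3k$ edges. So there are $\Theta(k^{-5/2}x_0^{-k}k!)$ networks with $k$ internal vertices. The \emph{random network} takes the value $\net$ with probability $x_0^{|\net|}/(y_0\,|\net|!)$, where $y_0$ is the normalising constant. It satisfies
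\begin{equation}\label{eq:nettail}
\PP[|\net|=k]=\Theta(k^{-5/2}).
\end{equation}

\section{Proof strategy}\label{sec:strategy}
The largest block of $P^c(n)$ behaves like $K_m$ with independent random networks on its edges. Its circumference is then $c_w(K_m)$, where $w_e$ is the length of a longest path between the poles of the network on $e$. These weights have infinite variance, which is why Theorem~\ref{thm:core} allows heavy tails.

To prove Theorem~\ref{thm:core} we allow several cycles and charge a fee $\lambda$ for each. There are two errors.

First, the relaxation may overestimate $c_w$. Two cycles can be merged near a vertex $u$ while keeping everything that they cover in two pieces at $u$. The merge is therefore profitable unless a third piece has weight of order about $\lambda$. This has probability about $\lambda^{-3}$, and the total error is about $m\lambda^{-2}$.

Second, the relaxation fluctuates. Splitting the tree that encodes a map of size $n$ changes about $n^{1/4}$ edges. So the relaxation is additive up to about $\min\{n,\lambda n^{1/4}\}\le\lambda^{2/3}\sqrt n$. This yields a linear mean and fluctuations of order about $\lambda^{2/3}\sqrt m$. The choice $\lambda=m^{3/16}$ makes both errors $m^{5/8}$.

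Finally, a long cycle covers the same proportion of a large network as it does of the whole block. Hence large networks contribute nothing to $c(P)-\kappa b_1(P)$ on the scale $n^{2/3}$.

\section{Cycle packings}\label{sec:packings}
Fix $\lambda>0$. For a graph $G$ with edge weights $w$, let
\[
\psi(G,w)=\max_{\cC}\Bigl(\sum_{e\in\cC}\min\{w_e,\lambda\}-\lambda|\cC|\Bigr),
\qquad
\Psi(G,w)=\psi(G,w)+\sum_e\max\{w_e-\lambda,0\},
\]
where the maximum is over all cycle packings. The function $\psi$ is monotone under taking subgraphs and additive over disjoint unions. Both $\psi$ and $\Psi$ are non-decreasing and $1$-Lipschitz in each weight.

Throughout this section $G$ is a $2$-connected plane graph with $m$ edges, and
\[
L=3\lceil\log_2m\rceil+2.
\]

\begin{lem}\label{lem:delete}
Let $G$ have maximum degree at most $\Delta$, and let $S$ be a set of vertices. Let $F$ be the set of edges with an end within distance $4\Delta\log m+2$ of $S$. Then
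\[
\psi(G-S,w)\ge\psi(G,w)-\lambda(2|F|+1).
\]
\end{lem}

We call cycles $R_0,\dots,R_L$ \emph{nested rings} if they bound open discs $D_0,\dots,D_L$ such that, for all $j<L$, we have $\overline{D_j}\subset D_{j+1}$ and every path that joins two vertices of $R_j$ and otherwise lies outside $\overline{D_j}$ meets $R_{j+1}$. By Lemma~\ref{lem:holes}, a hole and its $L$ nearest ancestors are bounded by nested rings.

\begin{lem}\label{lem:rings}
Let $R_0,\dots,R_L$ be nested rings, and let $\cC$ be a cycle packing with exactly $q$ cycles contained in $D_L$. For some $k\in\{L-1,L\}$ there is a subgraph of $G$ that contains all edges of $\cC$ in $D_0$ and is a vertex-disjoint union of
\begin{itemize}
\item at most $q$ cycles contained in $D_k$, and
\item at most one path, which has two distinct ends on $R_k$ and otherwise lies in $D_k$.
\end{itemize}
\end{lem}

This lemma lets us merge all cycles that come near a given vertex.

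\begin{lem}\label{lem:merge}
Let $u$ be a vertex, let $a\ge1$, and let $U_1\ne U_2$ be pieces of level $a+2L$ at $u$. Let $\cC$ be a cycle packing in which $r$ cycles have a vertex within distance $2a$ of $u$. Then some cycle packing $\cC'$ with $|\cC'|\le|\cC|-r+1$ contains all edges of $\cC$ in $U_1\cup U_2$. If $U_i$ is a single edge incident with $u$, then we can also require that it lies in $\cC'$.
\end{lem}

For $i\in\{1,2\}$, let $h_i(u)$ be the total weight of the edges outside the $i$ heaviest pieces of level $4L+6$ at $u$. Put
\[
H_i=\sum_{u:\ h_i(u)\ge\lambda/2}h_i(u).
\]

\begin{thm}\label{thm:relax}
We have $\Psi(G,w)-H_2\le c_w(G)\le\Psi(G,w)+\lambda$. Moreover, $c_w(G,e)\ge\Psi(G,w)-\lambda-H_1$ for every edge $e$.
\end{thm}

\section{Random $3$-connected maps}\label{sec:maps}

\subsection{Binary trees and their closure}
A \emph{binary tree} is a plane tree with vertices of degree three (\emph{nodes}) and of degree one (\emph{leaves}), in which the nodes are properly coloured black and white. If it has $|T|=n\ge1$ nodes, then it has $n+2$ leaves. Let $i(T)$ be its number of black nodes. We \emph{plant} the tree by marking a leaf, whose neighbour is called the \emph{root}.

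A \emph{dissection} is a properly $2$-coloured plane graph whose outer face is bounded by a $6$-cycle (the \emph{hexagon}), whose inner faces have degree four, and in which every $4$-cycle bounds a face. We require at least one inner vertex.

The \emph{closure} of a binary tree is built as follows. Regard the edges to the leaves as dangling half-edges, called \emph{stems}, and walk around the tree. Whenever a stem is followed by three sides of complete edges, join it to the vertex reached after the third side. This creates a face of degree four, and the new edge counts as complete from then on. The order of these operations does not matter. When none is possible, join the remaining stems to a surrounding hexagon so that all inner faces have degree four.

\begin{thm}[Fusy, Poulalhon, and Schaeffer \cite{FPS}]\label{thm:FPS}
The closure is a bijection from binary trees with $i$ black and $j$ white nodes to dissections with $i$ black and $j$ white inner vertices.
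\end{thm}

We also use the classical correspondence recalled in \cite{FPS}. The radial graphs of $3$-connected plane graphs are exactly the $2$-coloured quadrangulations with at least six faces in which every $4$-cycle bounds a face. The black points are the vertices, and each face of the quadrangulation gives the edge between its two black points.

Let $K$ be a rooted $3$-connected map with $m$ edges. Deleting the edge of $Q(K)$ at the root corner leaves a dissection with $m-4$ inner vertices, and the root vertex of $K$ lies on its hexagon. Let $T(K)$ be the corresponding binary tree.

Conversely, let $T$ be a binary tree with $n$ nodes. Surround the hexagon $u_1\dots u_6$ of its closure by a second hexagon $u_1'\dots u_6'$, add the edges $u_ju_j'$, and join a new white vertex to the three black vertices among the $u_j'$. Every $4$-cycle through a new vertex bounds one of the nine new faces. So we obtain the radial graph of a $3$-connected map $G(T)$ with $n+11$ edges. The graphs $K$ and $G(T(K))$ have a common subgraph containing all but $O(1)$ edges of each.

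\subsection{Labels}
Walk around a planted tree, starting just after the marked leaf, and label the corners of the nodes. The first label is $0$. Each side of an edge between two nodes adds $1$, and each stem subtracts $2$. Going around a whole subtree also subtracts $2$, and a full turn subtracts $6$.

The three corners of a node therefore have labels $\ell,\ell-2,\ell-4$. We call $\ell$ the \emph{label} of the node. Its first and second child, if present, have labels $\ell+1$ and $\ell-1$. Let $M(T)$ be the largest label, and let $\Lambda_t(T)$ be the set of nodes with label at least $M(T)-t$.

The closure joins a stem that follows a corner labelled $\ell$ to the first later corner labelled $\ell+1$, where the labels drop by $6$ on each further turn. If there is no such corner, the stem goes to the hexagon, and then $\ell\ge M(T)-6$. Hence the labels of nodes that are adjacent in the closure differ by at most $11$, and
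\begin{equation}\label{eq:labeldist}
\text{every node within distance $r$ of the hexagon lies in }\Lambda_{11r}(T).
\end{equation}
Planting at another leaf changes the difference between $M(T)$ and the label of any node by at most $6$. A node of largest label is adjacent to a leaf, so every tree has a planting with $M(T)\le6$.

\subsection{Random trees and maps}
Let $T_n$ be the random planted tree with $n$ nodes whose law is proportional to $x^{i(T)}$. Let $T_n^\sigma$ be $T_n$ conditioned on the root having colour $\sigma\in\{\bullet,\circ\}$. Write $z_n$ and $z_n^\sigma$ for the normalising sums.

Choose $p_\bullet,p_\circ\in(1/4,1)$ with
\[
4p_\bullet p_\circ=1\qquad\text{and}\qquad x=\frac{p_\circ(1-p_\bullet)^3}{p_\bullet(1-p_\circ)^3}.
\]
Consider the critical branching process in which each of the two possible children of a node of colour $\sigma$ is present independently with probability $p_\sigma$. Given the colour of the root, a tree $T$ has probability proportional to $x^{i(T)}\rho^{|T|}$, where $\rho=p_\bullet(1-p_\circ)^2/(1-p_\bullet)$. So $T_n^\sigma$ is this process conditioned on having $n$ nodes. The generating functions satisfy an irreducible aperiodic polynomial system, and \cite[Theorem VII.6]{FS} gives constants $a_\sigma>0$ with
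\begin{equation}\label{eq:zn}
z_n^\sigma\rho^n=a_\sigma n^{-3/2}\bigl(1+O(1/n)\bigr).
\end{equation}

\begin{lem}\label{lem:compare}
Let $m\ge12$ and $n\ge1$, and let $f$ be a non-negative function on planted trees in (ii) and on plane graphs in (iii).
\begin{enumerate}
\item The sum of $x^{v(K)}$ over all rooted $3$-connected maps with $m$ edges is $\Theta(m^{-5/2}\rho^{-m})$.
\item The expected sum of $f$ over the $m-2$ plantings of $T(K_m)$ is $O(m)\,\E f(T_{m-4})$. In particular, $\E f(T(K_m))=O(\E f(T_{m-4}))$ if $f$ does not depend on the planting.
\item $\E f(G(T_n))=O(\E f(K_{n+11}))$.
\end{enumerate}
\end{lem}

In the rest of this section $N$ is a large integer, and all estimates are uniform in the stated ranges of $n$ and $m$. Put $\nu=1/(1+2p_\bullet)$, so that $1/3<\nu<2/3$.

\begin{lem}\label{lem:tree}
Let $n\le2N$ and $\sigma\in\{\bullet,\circ\}$. Wop the tree $T=T_n^\sigma$ has the following properties.
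\begin{enumerate}
\item $i(T)=\nu n+O(\sqrt n\log N)$.
\item All labels are $\Ot(n^{1/4})$.
\item $|\Lambda_t(T)|\le(t+2)^4\log^2N$ for all integers $t\ge0$.
\end{enumerate}
\end{lem}

A $3$-connected map with at most $2N$ edges is \emph{tame} if, for all $r\ge1$, at most $(14r)^4\log^2N$ points lie within distance $r$ of any one vertex. Let $\bar\psi(G)$ be the expectation of $\psi(G,w)$ over independent weights distributed like $W$.

\begin{lem}\label{lem:tame}
\leavevmode
\begin{enumerate}
\item For $12\le m\le2N$ and $n\le N$, the maps $K_m$ and $G(T_n^\sigma)$ are tame wop.
\item Let each of $G$ and $G'$ be a disjoint union of at most three tame maps. If they have a common subgraph containing all but at most $s\ge1$ edges of each, then $\bar\psi(G)-\bar\psi(G')=\Ot(\lambda s)$.
\end{enumerate}
\end{lem}

The next two lemmas control the two errors described in Section~\ref{sec:strategy}. The weights are as in Theorem~\ref{thm:core}.

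\begin{lem}\label{lem:pieces}
Let $1<\beta<3/2$ and $N/4\le m\le N$. There is an event $\mathcal E$, holding wop, such that the weighted map $K_m$ satisfies
\[
\E\Bigl[\mathbf 1_{\mathcal E}\sum_u\bigl(h_1(u)^\beta+h_2(u)^{2\beta}\bigr)\Bigr]=\Ot(m).
\]
\end{lem}

\begin{lem}\label{lem:concentration}
Let $\lambda=N^{3/16}$. There is a number $\gamma_N=O(1)$ such that, for every $\eps>0$ and all $n\le N$,
\[
\E\bigl(\bar\psi(G(T_n))-\gamma_Nn\bigr)^2=\Ot(N^{1/4}n^{1+\eps}).
\]
\end{lem}

\section{The largest block}\label{sec:block}
Take $x=x_0$. Let $J_m$ be obtained from $K_m$ by replacing the edges with independent random networks $\net_e$. The next lemma transfers properties of $J_m$ to the largest block and to large networks.

\begin{lem}\label{lem:transfer}
Let $\cA$ be a class of $2$-connected planar graphs that is closed under isomorphism and satisfies $\PP[J_m\in\cA]\to0$. Then
\begin{enumerate}
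\item $\PP[B_1(P^c(n))\in\cA]\to0$;
\item the random network satisfies $\PP[|\net|\ge s,\ \net^+\in\cA]=o(s^{-3/2})$ as $s\to\infty$.
\end{enumerate}
\end{lem}

\section{Proofs of main results}\label{sec:mainproofs}

\subsection{Proof of Theorem~\ref{thm:core}}
Fix a small $\eps>0$. Let $N$ be a power of two with $N/4\le m\le N$, and let $\lambda=N^{3/16}$. All statements below hold whp, uniformly in $m$.

We have $H_1\le(\lambda/2)^{1-\beta}\sum_uh_1(u)^\beta$ and $H_2\le(\lambda/2)^{1-2\beta}\sum_uh_2(u)^{2\beta}$. Take $\beta$ close to $3/2$. Lemma~\ref{lem:pieces} and Markov's inequality give
\[
H_1\le N^{29/32+\eps}\qquad\text{and}\qquad H_2\le N^{5/8+\eps}.
\]
Theorem~\ref{thm:relax} now yields (ii), and also
\[
\sum_ew_e-c_w(K_m)=\sum_e\min\{w_e,\lambda\}-\psi(K_m,w)+O(N^{5/8+\eps}).
\]

Given $K_m$, the first two terms on the right are $1$-Lipschitz functions of each of the independent variables $\min\{w_e,\lambda\}$. By the Efron--Stein inequality, both have conditional variance at most $m\lambda\,\E W=O(N^{19/16})$. So we may replace them by $m\,\E\min\{W,\lambda\}$ and $\bar\psi(K_m)$.

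By Lemmas~\ref{lem:tame} and~\ref{lem:compare}(ii), both $K_m$ and $G(T(K_m))$ are tame, and their values of $\bar\psi$ differ by $\Ot(\lambda)$. Lemmas~\ref{lem:concentration} and~\ref{lem:compare}(ii) and Markov's inequality then give $\bar\psi(K_m)=\gamma_Nm+O(N^{5/8+\eps})$. With $\delta_N=\E\min\{W,\lambda\}-\gamma_N$ we obtain
\begin{equation}\label{eq:dyadic}
\sum_ew_e-c_w(K_m)=\delta_Nm+O(N^{5/8+\eps}).
\end{equation}

For $m=N$, equation \eqref{eq:dyadic} holds whp with both $N$ and $2N$. Hence $\delta_{2N}-\delta_N=O(N^{-3/8+\eps})$. Summing over powers of two shows that $\delta_N$ converges to a limit $\delta$, with $\delta_N-\delta=O(N^{-3/8+\eps})$. As $\eps$ was arbitrary, this proves (i). \qed

\subsection{Proof of Corollary~\ref{cor:core}}
Apply Theorem~\ref{thm:core} with $W=1$ and put $\kappa_x=1-\delta$. The map $K_m$ has at least $m/3$ vertices, so $c(K_m)=\Omega(m^{\log_32})$ by Theorem~\ref{thm:chenyu}. Since $\log_32>0.63>5/8$, we must have $\kappa_x>0$. \qed

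\subsection{Proof of Theorem~\ref{thm:main}}
The largest component of $P(n)$ has $n-O_p(1)$ vertices \cite{MSW}. Given its vertex set, it is a uniformly random connected planar graph. So it suffices to treat $P=P^c(n)$.

Let $W$ be the length of a longest path between the poles of the random network $\net$, and let $w_e$ be this length for the network $\net_e$ in $J_m$. We have $1\le W\le|\net|+1$. By \eqref{eq:nettail}, Theorem~\ref{thm:core} applies and $\max_e|\net_e|=O_p(m^{2/3})$.

A cycle of $J_m$ either lies in a single network or runs through the networks along a cycle of $K_m$. By Corollary~\ref{cor:core}, whp $c_w(K_m)\ge c(K_m)=\Omega(m)$, and then $c(J_m)=c_w(K_m)$. Theorem~\ref{thm:core}(i) and Lemmas~\ref{lem:tree}(i) and~\ref{lem:compare}(ii) give
\begin{equation}\label{eq:two}
c(J_m)=\sum_ew_e-\delta m+o_p(m^{2/3}),
\qquad
v(J_m)=\sum_e|\net_e|+\nu m+o_p(m^{2/3}).
\end{equation}
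By the law of large numbers, $c(J_m)/v(J_m)$ converges in probability to
\[
\kappa=\frac{\E W-\delta}{\E|\net|+\nu}>0.
\]
Moreover, $c_w(K_m)\le v(K_m)+\sum_e(w_e-1)$ and $\E W-1<\E|\net|$, so $\kappa<1$.

Every edge of a network lies on a path between its poles. Hence Theorem~\ref{thm:core}(ii) shows that whp every edge of $J_m$ lies on a cycle of length at least $c(J_m)-o(m)$. For $\eta>0$, let $\cA_\eta$ be the class of $2$-connected planar graphs $B$ that have an edge for which the longest cycle through it differs in length from $\kappa v(B)$ by more than $\eta v(B)$. We have shown that $\PP[J_m\in\cA_\eta]\to0$. By Lemma~\ref{lem:transfer}(i) and Theorem~\ref{thm:known}(ii), whp $c(P)=c(B_1(P))$, and (iii) holds.

Now let $Y=W-\kappa|\net|$, so that $|Y|\le|\net|+1$. If $|\net|\ge1$, then $W+1$ is the length of a longest cycle in $\net^+$ through the edge between the poles. So if $\eta<1$ and $\net^+\notin\cA_\eta$, then $|Y|\le\eta|\net|+5$. By \eqref{eq:nettail} and Lemma~\ref{lem:transfer}(ii),
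\[
\PP[|Y|>s]\le\PP[\eta|\net|>s-5]+\PP[|\net|\ge s-1,\ \net^+\in\cA_\eta]\le\bigl(O(\eta^{3/2})+o(1)\bigr)s^{-3/2},
\]
where the implicit constant does not depend on $\eta$. Thus $\PP[|Y|>s]=o(s^{-3/2})$.

Let $Y_e=w_e-\kappa|\net_e|$ and truncate these variables at $\pm m^{2/3}$. Whp the truncation changes none of them. It changes the mean of their sum by $o(m^{2/3})$, and the truncated sum has variance $o(m^{4/3})$. Therefore $\sum_eY_e=m\,\E Y+o_p(m^{2/3})$. Since $\E Y=\delta+\kappa\nu$, it follows from \eqref{eq:two} that
\[
c(J_m)-\kappa v(J_m)=o_p(m^{2/3}).
\]
Applying Lemma~\ref{lem:transfer}(i) to the classes $\{B:|c(B)-\kappa v(B)|>\eta\, v(B)^{2/3}\}$ proves (i). Statement (ii) follows from (i) and Theorem~\ref{thm:known}(i). \qed

\section{Proofs of auxiliary results}\label{sec:auxproofs}

\subsection{Proof of Lemma~\ref{lem:holes}}
The graph $G_j$ is $2$-connected, so its faces are discs bounded by cycles. A vertex on the boundary of a hole is incident with a face at distance at most $2j-1$ from $u$ and with one at distance at least $2j+1$. So it is at distance $2j$. The vertices outside $G_j$ are those that lie on no face at distance at most $2j-1$. This gives (i), and (ii) follows.

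Suppose that a path $P$ as in (iii) misses $\partial D'$. Then all vertices of $P\cup\partial D$ are at distance at least $2j+2$ from $u$. The graph $P\cup\partial D$ has two regions besides $D$. Each of them contains a face of $G$ incident with an edge of $\partial D$, and such a face is within distance $2j+1$ of $u$. A shortest radial path from this face to $u$ avoids $P\cup\partial D$. So both regions contain $u$, a contradiction. \qed

\subsection{Proof of Lemma~\ref{lem:delete}}
We may assume that $S\neq\emptyset$ and that all weights are at most $\lambda$. Let $\cC$ attain $\psi(G,w)$. Colour the faces by $\chi(f)\in\{0,1\}$ so that exactly the edges of $\cC$ separate faces of different colours. For a face $f$ at distance $2j+1$ from $S$, put
\[
\theta(f)=1-\max\{1/m,\ (1+1/\Delta)^{-j}\}.
\]
Along the edge between faces $f$ and $f'$, send a flow of value $|\theta(f)\chi(f)-\theta(f')\chi(f')|$, directed so that the larger value of $\theta\chi$ is on the left. This is a circulation, and it avoids $S$.

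Consider a vertex, and let $1-s$ be the largest value of $\theta$ on its faces. The other values are at least $1-s-s/\Delta$. At most two edges at the vertex belong to $\cC$, and each carries at most $1-s$. Every other edge carries at most $s/\Delta$. The sum of these amounts is at most $2$, so at most one unit passes through the vertex.

Outside $F$, the edges of $\cC$ carry $1-1/m$ and all other edges carry nothing. So the weight of the circulation is at least $\sum_{e\in\cC}w_e-\lambda|F|-\lambda$.

The polytope of circulations with unit vertex capacities in a digraph is integral. Hence the support of our circulation contains a cycle packing $\cC'$ of at least the same weight. At most $|F|$ cycles of $\cC'$ use an edge of $F$, and all the others are cycles of $\cC$. Thus $|\cC'|\le|\cC|+|F|$, and the lemma follows. \qed

\subsection{Proof of Lemma~\ref{lem:rings}}
Let $E_0$ be the set of edges of $\cC$ in $D_0$. Consider sets $H$ of edges in $D_L$ in which every vertex of $D_L$ has degree $0$ or $2$. Such a set splits into \emph{loops}, which are cycles contained in $D_L$, and \emph{arcs}, whose ends lie on $R_L$ and may coincide. We call $H$ \emph{admissible} if it contains $E_0$ and has at most $q$ loops. The edges of $\cC$ in $D_L$ form an admissible set.

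Choose an admissible $H$ with the fewest edges outside the rings and, subject to this, with the fewest edges. Then every loop and every arc contains an edge of $E_0$.

\smallskip
\emph{Step 1: there are no valleys.}
For $1\le k\le L$, a \emph{valley of level $k$} is a part of a loop or arc that has both ends on $R_k$ and otherwise lies in $D_k\setminus\overline{D_0}$. Suppose that one exists, and take $k$ as large as possible. A valley with coinciding ends, or of level $L$, would be a whole loop or arc without an edge of $E_0$. So $k<L$ and the ends are distinct.

A valley $V$ of level $k$ and a segment $I$ of $R_k$ bound a region in $D_k$ that does not contain $D_0$. Choose $V$ so that this region is minimal. Then no edge of $H$ lies in its interior. Extend $V$ at both ends for as long as $H$ runs along $I$. Call the resulting path $V'$, and let $I'$ be the remaining segment of $I$. It has at least one edge, since otherwise $V\cup I$ would be a loop.

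If $H$ misses the interior of $I'$, then replacing $V'$ by $I'$ gives an admissible set with fewer edges outside the rings. Otherwise, take a maximal subpath of $H$ in the interior of $I'$, possibly a single vertex. At both of its ends $H$ leaves $\overline{D_k}$. By the definition of nested rings, it reaches $R_{k+1}$ in both directions before returning to $R_k$. This gives a valley of level $k+1$. Both cases are contradictions.

\smallskip
\emph{Step 2: the number of strands doubles.}
A \emph{$k$-strand} is a subpath of $H$ from $R_0$ to $R_k$ whose interior lies in the open annulus between these rings. Let $t_k$ be the number of $k$-strands. We claim that
\begin{equation}\label{eq:double}
t_{k-3}\ge2t_k\qquad\text{whenever }k\ge4\text{ and }t_k\ge3.
\end{equation}

The $k$-strands cut the annulus into $t_k$ \emph{channels}. By Step 1, every edge of $H$ inside a channel lies on a path in that channel with both ends on $R_0$. Call a channel \emph{clear} if none of these paths meets $R_{k-3}$. Each $k$-strand contains a $(k-3)$-strand, and each channel that is not clear contains two more. So \eqref{eq:double} follows if no two adjacent channels are both clear.

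Suppose that $a,b,c$ are consecutive strands with clear channels between them. For $j\in\{k-3,k-2,k-1\}$, the ring $R_j$ separates $R_0$ from $R_k$. So it contains a path $X_j$ from $a$ to $b$ across the first channel and a path $Y_j$ from $b$ to $c$ across the second. The interiors of these paths avoid $H$. By Step 1, each strand, traversed from $R_0$, makes all its visits to $R_j$ before its first visit to $R_{j+1}$.

We can therefore replace $a,b,c$ by the following three internally disjoint paths, where \emph{inner} refers to the end on $R_0$:
\begin{itemize}
\item the inner part of $a$, then $X_{k-3}$, then the inner part of $b$;
\item the inner part of $c$, then $Y_{k-2}$, a part of $b$, $X_{k-2}$, and the outer part of $a$;
\item the outer part of $b$, then $Y_{k-1}$, then the outer part of $c$.
\end{itemize}
There is also a mirror-image replacement, with the roles of $a$ and $c$ exchanged. Both replacements keep $E_0$ and reduce the number of edges outside the rings. It remains to show that one of them does not increase the number of loops.

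Colour the faces in $D_L$ red and blue so that exactly the edges of $H$ separate the colours, and orient $H$ with red on the left. Then $b$ is directed opposite to $a$ and $c$, and both replacements are compatible with the orientation. Link the arcs, if there are any, by auxiliary edges into one directed cycle. Following the directed cycles from each of $a,b,c$ to the next of them defines a permutation $\pi$ of $\{a,b,c\}$. The two replacements compose $\pi$ with the two cyclic permutations of order three.

For every $\pi\in S_3$, one of these two products has at most as many cycles as $\pi$. If there are arcs, then at least one cycle still contains an auxiliary edge afterwards. So the corresponding replacement has no more loops than $H$. This contradicts the choice of $H$ and proves \eqref{eq:double}.

\smallskip
\emph{Step 3: conclusion.}
We have $t_1\le m$, so \eqref{eq:double} and the choice of $L$ give $t_{L-1}\le2$. Every loop or arc that meets $R_{L-1}$ contains at least two $(L-1)$-strands, so there is at most one. If $H$ has no arc, take $k=L$. Otherwise $H$ has exactly one arc, and all loops lie in $D_{L-1}$. The edges of $E_0$ on this arc lie on a single subpath that has distinct ends on $R_{L-1}$ and is otherwise in $D_{L-1}$. Keep only this subpath and the loops, and take $k=L-1$. \qed

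\subsection{Proof of Lemma~\ref{lem:merge}}
The $r$ cycles that come within distance $2a$ of $u$ are not contained in any hole of level $a$ or more.

Suppose first that $U_1\cup U_2$ lies in one hole of level $a+L$. Apply Lemma~\ref{lem:rings} to this hole and its ancestors of levels $a,\dots,a+L-1$. If the lemma provides a path, close it to a cycle along the ring that contains its ends. The resulting packing has at most $|\cC|-r+1$ cycles. In this case neither piece is an edge incident with $u$.

Suppose now that there is no such hole. If $U_i$ is the edge set of a hole, apply Lemma~\ref{lem:rings} to that hole and its ancestors of levels $a+L,\dots,a+2L-1$. This gives a disc, some cycles in it, and possibly a path $P_i$ across it. If $U_i$ is a single edge of $G_{a+2L}$, let $P_i$ be that edge.

By assumption the discs are disjoint, and a piece that is a single edge is not inside a disc. The discs together contain at most $|\cC|-r$ of the cycles that we obtained. Deleting everything inside the discs from $G$ leaves a $2$-connected graph $G'$.

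If $P_1$ and $P_2$ both exist, Menger's theorem gives two disjoint, possibly trivial, paths in $G'$ from the ends of $P_1$ to the ends of $P_2$. Together with $P_1$ and $P_2$ they form a cycle. If only one $P_i$ exists, complete it to a cycle by a path in $G'$. In each case we add at most one cycle, and it is disjoint from the cycles in the discs. \qed

\subsection{Proof of Theorem~\ref{thm:relax}}
The upper bound follows by regarding a heaviest cycle as a packing. For the lower bound, assume first that $h_2(u)<\lambda/2$ for all $u$.

For $a\le2L+6$, \emph{merging at $(u,a)$} means applying Lemma~\ref{lem:merge} to the two heaviest pieces of level $a+2L$ at $u$. The remaining pieces have total weight at most $h_2(u)$. So merging loses weight less than $\lambda/2$, and every piece of weight at least $\lambda/2$ is one of the two that are kept.

Among the packings that attain $\psi(G,w)$, let $\cC$ have the most cycles. Each of its cycles has weight at least $\lambda$, since otherwise we could delete it.

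We claim that $|\cC|\le1$. If not, let $u_0u_1\dots u_d$ be a shortest radial path between two distinct cycles of $\cC$, say from $C_1$ to $C_2$. If $d\le4L+12$, then merging at $(u_0,2L+6)$ saves a fee of $\lambda$ and loses less than $\lambda/2$. This is a contradiction.

So let $d>4L+12$, and let $U=\{u_4,u_6,\dots,u_{d-4}\}$. By the minimality of $d$, the set $U$ is at distance at least $4$ from every cycle of $\cC$. The $2$-connected graph $G\langle U\rangle$ is therefore disjoint from $\cC$, and it contains a cycle $C_0$ through $u_4$ and $u_{d-4}$. Add $C_0$ to $\cC$ and merge at $(u_0,2)$. The result has at most $|\cC|$ cycles.

The cycle $C_2$ and the path $u_{d-4}\dots u_d$ lie in one hole of level $2L+2$ at $u_0$. The edges in this hole have weight at least $\lambda$, so they form one of the two pieces that were kept. Hence $C_2$ is still a cycle of the packing, and another cycle passes through $u_{d-4}$. Merging at $(u_d,2)$ now leaves fewer than $|\cC|$ cycles. The total loss is less than $\lambda$, which is again a contradiction. This proves the claim.

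Next, suppose that an edge $e$ with $w_e>\lambda$ is not in $\cC$, and let $u$ be one of its ends. If $\cC$ has a vertex within distance $2$ of $u$, then merging at $(u,1)$ adds $e$ and does not increase the number of cycles. It gains $\lambda$ and loses less than $\lambda/2$. Otherwise we can add to $\cC$ the boundary of a face incident with $e$, which gains at least its fee. Both cases contradict the choice of $\cC$.

Thus $\cC$ contains every edge of weight greater than $\lambda$. Either $\cC$ is empty and $\Psi(G,w)=0$, or it is a single cycle of weight $\Psi(G,w)+\lambda$. In both cases $c_w(G)\ge\Psi(G,w)$.

For general weights, consider each vertex $u$ with $h_2(u)\ge\lambda/2$, and set to zero all weights outside the two heaviest pieces of level $4L+6$ at $u$. The new weights $w'\le w$ satisfy our assumption, and their sum has decreased by at most $H_2$. Hence
\[
c_w(G)\ge c_{w'}(G)\ge\Psi(G,w')\ge\Psi(G,w)-H_2.
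\]

Finally, fix an edge $e$ and increase its weight by a large number $A$. The new value of $h_2(u)$ is at most the old value of $h_1(u)$, and $\Psi$ increases by at least $A-\lambda$. A heaviest cycle now has weight $A+c_w(G,e)$. The lower bound just proved gives the last assertion. \qed

\subsection{Proof of Lemma~\ref{lem:compare}}
Root a dissection at one of the three black vertices of its hexagon, and give it weight $x^i$ if it has $i$ black inner vertices. Let $d_n$ be the total weight of the rooted dissections with $n$ inner vertices. By Theorem~\ref{thm:FPS}, rooted dissections with a marked leaf of their tree correspond bijectively to planted trees with a marked black vertex of the hexagon. Hence
\[
(n+2)\,d_n=3z_n.
\]
The same identity holds when the objects on both sides carry an additional factor $f(T)$.

Let $k_m$ be the sum in (i). Deleting the radial edge at the root corner is an injection from rooted $3$-connected maps with $m$ edges to rooted dissections with $m-4$ inner vertices. The construction of $G(T)$, with a root corner determined by the root of the dissection, is an injection from rooted dissections with $n$ inner vertices to rooted $3$-connected maps with $n+11$ edges. Each injection multiplies weights by a constant.

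So $k_m=O(d_{m-4})$ and $d_n=O(k_{n+11})$. By \eqref{eq:zn} we obtain (i), and the image of each injection carries a proportion of the total weight that is bounded away from zero. This gives (ii) and (iii). \qed

\subsection{Proof of Lemma~\ref{lem:tree}}
By \eqref{eq:zn}, the branching process has exactly $n$ nodes with probability $\Omega(N^{-3/2})$. So it suffices to bound the probability that the unconditioned process has $n$ nodes and violates one of the properties.

The numbers of children of the black nodes, exposed one at a time, are independent with mean $2p_\bullet$. By Hoeffding's inequality and a union bound over $i\le n$, wop the first $i$ of them have sum $2p_\bullet i+O(\sqrt n\log N)$ for every $i$. This proves (i).

Under the grandparent relation, the black nodes form at most two critical Galton--Watson trees with bounded offspring. Such a tree, conditioned on having $k$ nodes, has height at least $h$ with probability $O(e^{-\Omega(h^2/k)})$ \cite{ADJ}. Hence wop $T$ has height $O(\sqrt n\log N)$. The law of $T$ is unchanged if we exchange the two subtrees at each node independently with probability $1/2$. After this operation, the label of each node is a sum of independent signs, one for each ancestor. Hoeffding's inequality now gives (ii).

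For (iii), fix integers $t,M\ge0$ and put $\eta=\frac12(t+2)^{-4}$. Start the process at a node of colour $\sigma$ and label $M-j$. Let $Z$ be the number of nodes with label at least $M-t$, and set
\[
F_j^\sigma=\E\bigl[(1+\eta)^Z\,\mathbf 1\{\text{no label exceeds }M\}\bigr].
\]
Then $F_{-1}^\sigma=0$. Writing $\bar\sigma$ for the other colour, we have for $j\ge0$
\[
F_j^\sigma=(1+\eta\mathbf 1_{j\le t})\prod_{\pm}\bigl(1-p_\sigma+p_\sigma F_{j\pm1}^{\bar\sigma}\bigr).
\]

We claim that $F_j^\sigma\le1-\sqrt{p_\sigma}\,(j+2)^{-2}$ for all $j\ge-1$. The process is almost surely finite. By induction on the height and monotone convergence, it suffices to check that the recursion preserves this bound. Put $s=j+2\ge2$. Since $p_\sigma\sqrt{p_{\bar\sigma}}=\sqrt{p_\sigma}/2$, the product is at most
\[
\prod_\pm\Bigl(1-\frac{\sqrt{p_\sigma}}{2(s\pm1)^2}\Bigr)
=1-\frac{\sqrt{p_\sigma}}{s^2}-\frac{\sqrt{p_\sigma}\,(3-s^{-2})-p_\sigma/4}{(s^2-1)^2}
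\le1-\frac{\sqrt{p_\sigma}}{s^2}-\frac1{2s^4}.
\]
For $j\le t$, multiplying by $1+\eta$ adds at most $\eta\le1/(2s^4)$. This proves the claim.

In particular $F_M^\sigma\le1$. So the probability that $M(T)=M$ and $|\Lambda_t(T)|>(t+2)^4\log^2N$ is at most $e^{-(\log^2N)/4}$. A union bound over $M\le n$ and $t\le n$ proves (iii), which is trivial for larger $t$. \qed

\subsection{Proof of Lemma~\ref{lem:tame}}
The root vertex of $K_m$ lies on the hexagon. By \eqref{eq:labeldist} and Lemmas~\ref{lem:tree}(iii) and~\ref{lem:compare}(ii), wop at most $6+(11r+2)^4\log^2N$ points lie within distance $r$ of it, for all $r\ge1$. The law of $K_m$ is invariant under choosing a new root uniformly. A union bound over the $2m$ roots shows that $K_m$ is tame wop. Lemma~\ref{lem:compare}(iii) and \eqref{eq:zn} give the same for $G(T_n^\sigma)$.

For (ii), let $G''$ be the common subgraph, and let $S$ consist of the ends of the edges of $G$ outside $G''$. A tame map has maximum degree $O(\log^2N)$. So Lemma~\ref{lem:delete} applies to each component of $G$ with $|F|=\Ot(s)$. Therefore
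\[
\bar\psi(G)\ge\bar\psi(G'')\ge\bar\psi(G-S)\ge\bar\psi(G)-\Ot(\lambda s).
\]
The same holds for $G'$. \qed

\subsection{Proof of Lemma~\ref{lem:pieces}}
Let $\mathcal E$ be the event that $K_m$ is tame and that, for every choice of its root, every planting of $T(K_m)$ satisfies Lemma~\ref{lem:tree}(iii). This event holds wop by Lemmas~\ref{lem:compare}(ii) and~\ref{lem:tame}(i), and it does not depend on the root. So it suffices to show that the root vertex $u$ satisfies
\[
\E[\mathbf 1_{\mathcal E}(h_1(u)^\beta+h_2(u)^{2\beta})]=\Ot(1).
\]

Put $n=m-4$ and $t=22(4L+6)=O(\log N)$. Plant $T=T(K_m)$ so that $M(T)\le6$. Then the root of $T$ lies in $\Lambda_t=\Lambda_t(T)$. Let $s_1\ge s_2\ge\dots$ be the numbers of nodes in the components that remain when $\Lambda_t$ and the leaves are deleted from $T$. Set $s_j=1$ if there are fewer than $j$ components. On $\mathcal E$ there are $\Ot(1)$ components. By \eqref{eq:labeldist} and Lemma~\ref{lem:holes}(i), each of them lies in a single hole of level $4L+6$ at $u$.

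\smallskip
\emph{Step 1: reduction to the tree.}
Assign every edge of $K_m$ to one of its ends, without looking at the weights. The edges assigned to one component form a \emph{group}, and each remaining edge forms a group by itself. Every group is contained in a piece. On $\mathcal E$ there are $\Ot(1)$ groups, and the group of the $j$th component has $\Ot(s_j)$ edges.

Let $y_1,y_2,\dots$ be the weights of the groups other than that of the largest component. Then
\[
h_1(u)\le\sum_jy_j\qquad\text{and}\qquad h_2(u)\le\sum_jy_j-\max_jy_j.
\]
On $\mathcal E$ this gives $h_1(u)^\beta\le\Ot(1)\sum_jy_j^\beta$ and $h_2(u)^{2\beta}\le\Ot(1)\sum_{j<k}(y_jy_k)^\beta$. Given $K_m$, the $y_j$ are independent. By Minkowski's inequality, a group with $r$ edges has $\E y_j^\beta\le r^\beta\,\E W^\beta$. It is therefore enough to prove
\begin{equation}\label{eq:s2s3}
\E\bigl[\mathbf 1_{\mathcal E}(s_2s_3)^{3/2}\bigr]=\Ot(1).
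\end{equation}

\smallskip
\emph{Step 2: trees with small maximal label.}
The law of $T_k$ is invariant under planting at a uniformly chosen leaf. A planting with $M\le t+1$ must use a leaf adjacent to $\Lambda_{t+7}(T_k)$. So Lemma~\ref{lem:tree}(iii) gives $\PP[M(T_k)\le t+1]=\Ot(1/k)$ for $k\le N$. By \eqref{eq:zn},
\begin{equation}\label{eq:positive}
\sum_{T':\ |T'|=k,\ M(T')\le t+1}x^{i(T')}\rho^k=\Ot(k^{-5/2}).
\end{equation}

\smallskip
\emph{Step 3: cutting the tree.}
The node of a component that is closest to the root has label $M(T)-t-1$, and its parent lies in $\Lambda_t$. Cut the edge above this node for each of the three largest components, or for all components if there are fewer. This splits $T$ into at most four planted trees, each of which satisfies $M\le t+1$ in its own labelling. If their sizes are $k_1\ge k_2\ge\dots$, then $s_2\le k_2$ and $s_3\le k_3$, where missing sizes count as $1$.

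Given $M(T)$ and these trees, with the one containing the root listed first, the labels of all nodes in $T$ are known. The tree $T$ is then determined by the choice of at most three leaves adjacent to $\Lambda_t$. On $\mathcal E$ there are $\Ot(1)$ such choices. By Lemma~\ref{lem:compare}(ii), \eqref{eq:zn}, and \eqref{eq:positive}, the left side of \eqref{eq:s2s3} is at most
\[
\Ot(n^{5/2})\sum_{r=1}^4\ \sum_{\substack{k_1\ge\dots\ge k_r\ge1\\k_1+\dots+k_r=n}}(k_2k_3)^{3/2}\prod_{j=1}^rk_j^{-5/2}.
\]
Since $k_1\ge n/4$, each inner sum is $O(n^{-5/2}\log^2n)$. This proves \eqref{eq:s2s3}. \qed

\subsection{Proof of Lemma~\ref{lem:concentration}}
Put $X(T)=\bar\psi(G(T))$, and let $X=0$ for the tree without nodes. The value $X(T)$ does not depend on the planting, and $0\le X(T)=O(|T|)$. Let $\tau=N^{1/8}\log^CN$ for a sufficiently large constant $C$.

\smallskip
\emph{Step 1: splitting.}
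Take the marked leaf of $T_n$ and a uniformly random ordered pair of two further leaves. Delete the node at which the paths between these three leaves meet. This leaves three trees $T^1,T^2,T^3$, which we plant at the deleted node. Their sizes satisfy $n_1+n_2+n_3=n-1$. Let $\sigma$ be the colour opposite to that of the deleted node. Given $(\sigma,n_1,n_2,n_3)$, the three trees are independent and $T^j$ is distributed like $T_{n_j}^\sigma$.

Put $z_0^\sigma=1$ and $u_k^\sigma=(k+1)z_k^\sigma\rho^k$. The probability of $(\sigma,n_1,n_2,n_3)$ is proportional to $u_{n_1}^\sigma u_{n_2}^\sigma u_{n_3}^\sigma$, with an additional factor $x$ if the deleted node is black. By \eqref{eq:zn},
\[
u_k^\sigma=a_\sigma(k+1)^{-1/2}+O((k+1)^{-3/2}),
\qquad
\sum_{j=0}^ku_j^\sigma u_{k-j}^\sigma=\pi a_\sigma^2+O((k+1)^{-1/2}).
\]
Hence $n_1,n_2,n_3$ have the same law, and
\begin{equation}\label{eq:splitlaw}
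\sum_{k=1}^{n-1}\Bigl|\PP[n_1=k]-\frac1{2\sqrt{nk}}\Bigr|=O(n^{-1/2}).
\end{equation}

\smallskip
\emph{Step 2: $X$ is almost additive.}
Call an unmarked stem of $T^j$ \emph{internal} if the closure attaches it before the walk around $T^j$ returns to the marked leaf. This walk is a contiguous part of the walk around $T_n$. So an internal stem creates the same face in both closures, and hence the same edge in $G(T^j)$ and in $G(T_n)$.

Among the unmarked stems that are not internal, those following corners with the same label are attached either to one common node or to the hexagon. By Lemma~\ref{lem:tame}(i), wop all degrees in the closure are $\Ot(1)$. By Lemma~\ref{lem:tree}(ii), wop there are $\Ot(n^{1/4})$ different labels. So wop all but $\Ot(n^{1/4})$ stems are internal.

It follows that $G(T_n)$ and the disjoint union of the $G(T^j)$ have a common subgraph containing all but $\Ot(n^{1/4})$ edges of each. By Lemma~\ref{lem:tame}, the difference $X(T_n)-\sum_jX(T^j)$ is $\Ot(\lambda n^{1/4})$ wop. It is always $O(n)$, and $\min\{n,\lambda n^{1/4}\}\le\lambda^{2/3}\sqrt n$. Therefore
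\begin{equation}\label{eq:toll}
\Bigl\|X(T_n)-\sum_{j=1}^3X(T^j)\Bigr\|_2=O(\tau\sqrt n).
\end{equation}

\smallskip
\emph{Step 3: the colour of the root.}
As an unplanted tree, $T_k^\sigma$ has a density with respect to $T_k$ that is proportional to the number of leaves adjacent to nodes of colour $\sigma$. This number is $3i(T)-k+1$ for black and $2k-3i(T)+1$ for white. Let $k\ge\log^3N$. By Lemma~\ref{lem:tree}(i), the density is bounded, and wop it equals $1+O(k^{-1/2}\log N)$.

Let $f$ be a function that does not depend on the planting and satisfies $|f(T)|=O(|T|)$. For every fixed $\eta>0$ and large $N$ we obtain
\begin{equation}\label{eq:colour}
\E f(T_k^\sigma)=\E f(T_k)+O(\tau\sqrt k),
\qquad
\E f(T_k^\sigma)^2\le(1+\eta)\,\E f(T_k)^2+O(\tau^2k).
\end{equation}
For $k<\log^3N$ these bounds are trivial.

\smallskip
\emph{Step 4: the mean.}
Let $\mu_n=\E X(T_n)$ and $A_n=\sum_{k=1}^{n-1}\mu_k/\sqrt k$, so that $A_n=O(n^{3/2})$. By \eqref{eq:splitlaw}, \eqref{eq:toll}, and \eqref{eq:colour},
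\[
\mu_n=\frac{3A_n}{2\sqrt n}+O(\tau\sqrt n).
\]
Hence $A_{n+1}=(1+\frac3{2n})A_n+O(\tau)$, and consecutive values of $A_n/n^{3/2}$ differ by $O(\tau n^{-3/2})$. Put $\gamma_N=\frac32A_N/N^{3/2}$. Summing the differences from $n$ to $N$ gives
\begin{equation}\label{eq:mean}
\mu_n=\gamma_Nn+O(\tau\sqrt n)\qquad\text{for all }n\le N.
\end{equation}

\smallskip
\emph{Step 5: the second moment.}
Let $Y(T)=X(T)-\gamma_N|T|$ and $V_n=\E Y(T_n)^2$. Given $(\sigma,n_1,n_2,n_3)$, the variables $Y(T^j)$ are independent. By \eqref{eq:colour} and \eqref{eq:mean}, their conditional means are $O(\tau\sqrt n)$. Using \eqref{eq:toll}, and \eqref{eq:colour} with $\eta=\eps/3$, we get
\[
\sqrt{V_n}\le\sqrt{(3+\eps)\,\E V_{n_1}}+O(\tau\sqrt n).
\]
By \eqref{eq:splitlaw},
\[
(3+\eps)\,\E n_1^{1+\eps}=\Bigl(\frac{3+\eps}{3+2\eps}+O(n^{-1/2})\Bigr)n^{1+\eps}.
\]
The factor in brackets is bounded away from $1$ once $n$ exceeds a constant. For bounded $n$ we have $V_n=O(1)$. Induction on $n$ now gives $V_n\le A\tau^2n^{1+\eps}$ for a sufficiently large constant $A$. \qed

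\subsection{Proof of Lemma~\ref{lem:transfer}}
Give a labelled $2$-connected planar graph $B$ the weight $x_0^{v(B)}/v(B)!$. Let $Z_m$ be the total weight of such graphs with a marked $3$-connected component that has $m$ edges. By Whitney's theorem, the number of labelled $3$-connected planar graphs with $v$ vertices and $m$ edges is $v!/(4m)$ times the number of corresponding rooted maps.

Substituting networks shows two things. First, the weights normalised by $Z_m$ give the law of $J_m$, up to isomorphism. Second, by Lemma~\ref{lem:compare}(i),
\[
Z_m=\Theta\bigl(m^{-7/2}(y_0/\rho)^m\bigr).
\]
A graph $B$ has at most $v(B)$ components that are $3$-connected, so $\sum_mZ_m<\infty$ by Theorem~\ref{thm:BGW}. Hence $y_0\le\rho$ and $Z_m=O(m^{-7/2})$.

Let $P=P^c(n)$ and fix $A>0$. Let $\mathcal E_A$ be the event that $|b_1(P)-\alpha n|\le An^{2/3}$ and that $B_1(P)$ has a $3$-connected component whose number of edges lies in
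\[
I=[\zeta n-An^{2/3},\ \zeta n+An^{2/3}].
\]
By Theorem~\ref{thm:known}, $\liminf_n\PP[\mathcal E_A]$ tends to $1$ as $A\to\infty$.

Given $b_1(P)=k>n/2+1$ and the vertex set of $B_1(P)$, this block is uniformly distributed, because it can be exchanged for any $2$-connected planar graph on the same vertices. By Theorems~\ref{thm:known}(i) and~\ref{thm:BGW},
\[
\PP[\mathcal E_A,\ B_1(P)\in\cA]\le O(n^{-2/3}n^{7/2})\sum_{m\in I}Z_m\,\PP[J_m\in\cA]
=O(1)\max_{m\in I}\PP[J_m\in\cA],
\]
where the constants depend on $A$. The right side tends to $0$, which proves (i).

Let $q_k$ be the proportion of labelled $2$-connected planar graphs on $k$ vertices that belong to $\cA$. The density $g$ is positive. So (i) and Theorem~\ref{thm:known}(i) imply that the average of $q_k$ over $|k-\alpha n|\le n^{2/3}$ tends to $0$. Covering $[s,2s]$ by such intervals with bounded overlap gives
\[
\sum_{s\le k\le2s}q_k=o(s).
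\]
Given $|\net|=k\ge1$, the graph $\net^+$ is distributed like a $2$-connected planar graph on $k+2$ vertices chosen with probability proportional to its number of edges. So it lies in $\cA$ with probability at most $3q_{k+2}$. Using \eqref{eq:nettail} and summing over dyadic intervals proves (ii). \qed

\section{Discussion}\label{sec:discussion}
Our proof gives no closed formula for $\kappa$ and no useful numerical bounds on it. It would be interesting to have either.

The error term in Corollary~\ref{cor:core} comes from balancing two estimates, and we do not expect it to be optimal. In a $3$-connected map a cycle can visit almost every large part that lies behind a small cut. This suggests that the fluctuations there are Gaussian.

\begin{conjecture}
For every $x>0$, the random variable $(c(K_m)-\kappa_xm)/\sqrt m$ converges in distribution to a non-degenerate normal law.
\end{conjecture}

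We have not treated the uniformly random planar graph $P(n,m)$ with a prescribed number $m$ of edges, which is the model of \cite{KM}. Theorem~\ref{thm:core} holds for every vertex weight $x$, so it provides the input on $3$-connected maps for every density strictly between $1$ and $3$. What is missing is an analogue of Theorem~\ref{thm:known} and Lemma~\ref{lem:transfer} in which the numbers of vertices and edges are both fixed.

\begin{conjecture}
For every $1<\mu<3$, Theorem~\ref{thm:main} holds for $P(n,\lfloor\mu n\rfloor)$, with constants $\kappa$, $\alpha$, and $\xi$ that depend on $\mu$.
\end{conjecture}

\end{document}
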